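\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}

\begin{document}

\title[Chaos in a stochastic compressible fluid]{Chaos in the one-dimensional stochastic compressible Navier--Stokes equations}
\author{Claude}
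\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic compressible Navier--Stokes equations on the one-dimensional torus, driven by a white-in-time force of size $S$ which acts on every Fourier mode. We prove that, if the pressure coefficient $a^2$ and the damping are small and $a^{2-\theta}\le S\le a^{1+\theta}$, then the flow is chaotic, although it stays close to a uniform state. Every infinitesimal perturbation of every solution grows almost surely at the exponential rate $(\Lambda+o(1))S^{4/3}a^{-2/3}$, with an explicit constant $\Lambda>0$, and two distinct solutions driven by the same force never synchronize. For damping $a^2$ the threshold $S\approx a^2$ is sharp. After rescaling, the result covers any fixed pressure coefficient and force at large viscosity.
\end{abstract}

\maketitle

\section{Introduction}

A viscous barotropic gas on $\T=\mathbb R/\mathbb Z$, stirred by a random force, has density $\rho$ and velocity $u$ governed by
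\begin{equation}\label{NS}
\begin{cases}
\partial_t\rho+\partial_x(\rho u)=0,\\
\dd(\rho u)+\partial_x(\rho u^2+a^2\rho^\gamma)\,\dd t=(\partial_{xx}u-\varepsilon\rho u)\,\dd t+\rho\sum_{j\in\mathbb Z}\sigma_j(x)\,\dd W_j .
\end{cases}
\end{equation}
Here $\gamma\ge1$, $a>0$, $\varepsilon\ge0$, and the $W_j$ are independent Brownian motions. This is the system of Donatelli, Pescatore and Spirito \cite{DPS} with constant viscosity and no capillarity. For $\gamma=1$ it is the periodic version of the system of Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT}. We take
\begin{equation}\label{noise}
\sigma_0=S,\qquad \sigma_j=\frac{\sqrt2\,S\cos(2\pi jx)}{(2\pi j)^3},\qquad \sigma_{-j}=\frac{\sqrt2\,S\sin(2\pi jx)}{(2\pi j)^3}\qquad(j\ge1).
\end{equation}
This force is statistically homogeneous and non-degenerate, and it satisfies the hypothesis $\sum\|\sigma_j\|_{H^2}^2<\infty$ of \cite{DPS}. Initial data are deterministic and belong to
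\[
\mathcal X=\Big\{(\rho,u)\in H^3(\T)\times H^2(\T):\ \rho>0,\ \int_\T\rho\,\dd x=1\Big\}.
\]

The papers \cite{CGT,DPS} construct statistical equilibria for one-dimensional compressible fluids and leave their dynamical properties open. A basic question is whether the flow in such an equilibrium is predictable from the force. For the stochastic Burgers equation it is: solutions with the same mean and the same force merge \cite{Sinai,EKMS}. One could expect the same from \eqref{NS}, at least for a weak force, since the unforced gas comes to rest. We show that this expectation is wrong.

An infinitesimal perturbation $(r,w)$ of a solution $(\rho,u)$ solves
\begin{equation}\label{lin}
\begin{cases}
\partial_tr+\partial_x(ur+\rho w)=0,\qquad \int_\T r\,\dd x=0,\\
\partial_tw+\partial_x(uw+\gamma a^2\rho^{\gamma-2}r)+\varepsilon w=\rho^{-1}\partial_{xx}w-\rho^{-2}r\,\partial_{xx}u .
\end{cases}
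\end{equation}
We write $\underline\lambda$ and $\overline\lambda$ for the lower and upper limits of $t^{-1}\log\|(r,w)(t)\|_{L^2\times L^2}$ as $t\to\infty$. With independent standard exponential variables $\mathsf E_j$, put
\begin{equation}\label{constants}
\lambda_0=\frac{6^{1/3}\sqrt\pi}{2\,\Gamma(1/6)},\qquad
\mathfrak m=\E\Big(\frac1\gamma\sum_{j\ge1}\frac{\mathsf E_j}{(2\pi j)^{12}}\Big)^{1/3},\qquad
\Lambda=\lambda_0\mathfrak m,\qquad \omega=S^{4/3}a^{-2/3}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $\gamma\ge1$, $\theta\in(0,\frac12)$ and $\tau>0$. There is $a_0>0$ with the following property. Assume that
\begin{equation}\label{range}
0<a<a_0,\qquad 0\le\varepsilon\le a^2,\qquad a^{2-\theta}\le S\le a^{1+\theta}.
\end{equation}
Then for every $(\rho_0,u_0)\in\mathcal X$ and every nonzero $(r_0,w_0)\in L^2\times L^2$ with $\int r_0=0$,
\[
(\Lambda-\tau)\,\omega\le\underline\lambda\le\overline\lambda\le(\Lambda+\tau)\,\omega\qquad\text{almost surely.}
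\]
\end{theorem}

The instability persists at the nonlinear level.

\begin{theorem}\label{nosync}
Let $\gamma\ge1$ and $\theta\in(0,\frac12)$. There are $a_0,c>0$ such that, under \eqref{range}, any two solutions with distinct data in $\mathcal X$ and the same force satisfy
\[
\liminf_{T\to\infty}\frac1T\int_0^T\Big|\int_\T(\rho u-\bar\rho\bar u)\,\dd x\Big|^2\dd t\ge c\,\omega^2\qquad\text{almost surely.}
\]
\end{theorem}

The exponent $2$ in the lower bound for $S$ cannot be improved.

\begin{proposition}\label{stable}
Let $\gamma\ge1$, $\theta\in(0,\frac12)$, $\varepsilon=a^2$ and $0<S\le a^{2+\theta}$. If $a$ is small enough, then $\overline\lambda\le-a^2/4$ almost surely, for all data as in Theorem \ref{main}.
\end{proposition}

Suppose that $\partial_{xx}u$ is replaced by $\mu\,\partial_{xx}u$. The change of variables $t\mapsto\mu t$, $u\mapsto u/\mu$ gives back \eqref{NS} with parameters $(a/\mu,\ \varepsilon/\mu,\ S/\mu^{3/2})$. Theorem \ref{main} with $\theta=\frac14$ therefore has the following consequence, which includes the undamped equations.

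\begin{corollary}
Fix any $\gamma\ge1$, $a>0$ and $S>0$, and let $0\le\varepsilon\le a^2/\mu$. As the viscosity $\mu$ tends to infinity, $\underline\lambda$ and $\overline\lambda$ are almost surely equal to $(\Lambda+o(1))S^{4/3}a^{-2/3}\mu^{-1/3}$. In particular they are positive for all large $\mu$.
\end{corollary}

\begin{remark}
Theorem \ref{main} holds for every initial datum. It therefore determines, to leading order, the top Lyapunov exponent of every invariant measure on $\mathcal X$, and no uniqueness of that measure is needed. By Proposition \ref{apriori}, the density typically stays within $O(S/a)$ of $1$ and the velocity within $O(S)$ of its mean. The chaos thus occurs at vanishing Reynolds number.
\end{remark}

The mechanism can be described heuristically as follows. The force creates a density pattern of size $S/a$, which lives for a time $a^{-2}$. On shorter time scales viscosity makes the gas move as a rigid body. The total force on this body depends on the position of the pattern. Hence a small displacement $z$ obeys $\ddot z=Kz\dot B$, with $B$ a Brownian motion and $K\approx S^2/a$. This oscillator has exponent $\lambda_0K^{2/3}\approx\omega$, and $\omega\gg a^2$ exactly when $S\gg a^2$.

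\subsection{Comparisons with previous results}
We know of no earlier proof of a positive Lyapunov exponent for a stochastically forced compressible fluid.
\begin{itemize}
\item The stability estimates in \cite{CGT,DPS} use the relative entropy on finite time intervals. Theorems \ref{main} and \ref{nosync} show that, in the range \eqref{range}, no such estimate for \eqref{NS} can be uniform in time. Uniqueness of the invariant measure, which is asked for in both papers, cannot be obtained there by synchronization.
\item For incompressible flows with white noise, positive exponents are known for Galerkin truncations \cite{BBP,BP} and for particle trajectories \cite{BBPlag}. For the two-dimensional equations themselves, the exponent is known to be finite \cite{HPRY}, and the projective process is uniquely ergodic \cite{LLL,PR}. Exponents transverse to an invariant subspace are shown to be positive in \cite{HS}, for degenerate forces. Chaotic solutions for specially designed deterministic forces are constructed in \cite{chaotic}. Our result concerns the full partial differential equation with a non-degenerate force, and it gives the exact asymptotics.
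\item Several ideas are borrowed. The oscillator and the constant $\lambda_0$ come from the theory of random Schr\"odinger operators \cite{Hal,DG,CTT}, and the same oscillator governs inertial particles in random flows \cite{WM}. Adding a bounded corrector to the logarithm of a norm is a classical device \cite{Kha}; see also \cite{CH}. Non-degenerate noise is used to bring high frequencies back to low ones in \cite{HR,HPRY}. The variables $V$ and $\psi$ below go back to \cite{Kanel,KS}, and $V$ is the effective velocity used in \cite{DPS}.
\end{itemize}
The main difficulty is that a perturbation may be dominated by arbitrarily high frequencies, where it decays. We measure it in a negative Sobolev norm, weighted so that its viscous dissipation equals, to top order, the rate at which it injects noise into the total momentum. An explicit corrector then turns this dissipation into a gain. This gives a pointwise differential inequality, valid for all perturbations and all states of the fluid.

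\subsection{Open problems}
We do not treat the Korteweg term. A capillarity of order one erases the density pattern on the viscous time scale, so the mechanism above does not apply directly to the capillary systems of \cite{DPS}. The proof also uses the periodic boundary conditions and the exact power law in \eqref{noise}. It says nothing about small viscosity, or about forces with finitely many modes.

\subsection{State of the art for stochastic compressible fluids}
Invariant measures were constructed in \cite{CGT} for $\gamma=1$ on an interval, and in \cite{DPS} for Korteweg fluids on the torus with damping. In several dimensions the available objects are stationary weak solutions \cite{BFHM,BFH}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S2} sets up the equations in Lagrangian coordinates. Section \ref{S3} bounds the solution uniformly in time. Section \ref{S4} constructs the functional for perturbations, and Section \ref{S5} proves the main results. Appendix \ref{App} deals with the oscillator.

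\section{Stochastic setting and well-posedness}\label{S2}

\noindent\textbf{Notation and conventions.} We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(\T)$. By $\partial^{-1}f$ we mean the zero-mean primitive of $f-\int f$, and $\|f\|_k=\|\partial^kf\|$ for $k\in\mathbb Z$. By duality,
\begin{equation}\label{mult}
\|\phi f\|_{-3}\le C\|\phi\|_{H^3}\|f\|_{-3}\qquad\text{if }\textstyle\int f=0.
\end{equation}
Constants $c,C$ are positive and do not depend on $a,S,\varepsilon$ or on the initial data. We put $\delta=S/a$, so that $\omega=(S\delta)^{2/3}$. Throughout, $a$ is small and
\begin{equation}\label{standing}
0\le\varepsilon\le a^2,\qquad 0<\delta\le a^\theta .
\end{equation}

\subsection{Stochastic setting}
The $W_j$ are defined on a stochastic basis satisfying the usual conditions. By \eqref{noise}, $\sum_j\|\sigma_j\|_{C^2}^2\le CS^2$. The letter $M$ denotes continuous local martingales starting from zero. We use two standard facts.
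\begin{itemize}
\item[(M1)] If $\E\langle M\rangle_T=O(T)$, then $M_T/T\to0$ almost surely.
\item[(M2)] For every $\kappa>0$, $\sup_t(M_t-\kappa\langle M\rangle_t)<\infty$ almost surely. This also holds on a stochastic interval.
\end{itemize}

\subsection{Lagrangian formulation}
Let $X(t,y)$ be the position of the particle with mass label $y$. Thus $X(t,y+1)=X(t,y)+1$, $X_t=u(t,X)$ and $\rho(t,X)X_y=1$. Set
\[
v=X_y,\quad \varphi=\log v,\quad p=a^2v^{-\gamma},\quad P=\int\rho u\,\dd x,\quad U=u(t,X)-P,\quad V=U-\varphi_y .
\]
Then $\int v=1$ and $\int U=\int V=0$. With $\varsigma_j=\sigma_j(X)-\int\sigma_j(X)\,\dd y$, system \eqref{NS} gives $v_t=U_y$ and
\begin{align}
\dd P&=-\varepsilon P\,\dd t+\sum_j\Big(\int\sigma_j(X)\,\dd y\Big)\dd W_j,\label{eqP}\\
\dd U&=\big[(U_y/v-p)_y-\varepsilon U\big]\dd t+\sum_j\varsigma_j\,\dd W_j,\label{eqU}\\
\dd V&=\big[-p_y-\varepsilon U\big]\dd t+\sum_j\varsigma_j\,\dd W_j,\qquad -p_y=\gamma p\,(U-V).\label{eqV}
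\end{align}

\begin{proposition}
For every datum in $\mathcal X$, system \eqref{NS} has a unique global strong solution. Its paths are continuous in $\mathcal X$, and $u\in L^2_{\rm loc}H^3$. For data in $L^2\times L^2$, system \eqref{lin} has a unique solution with $(r,w)\in C(L^2\times L^2)$ and $w\in L^2_{\rm loc}H^1$.
\end{proposition}

\begin{proof}
The argument is standard; compare \cite[Section 2]{CGT}. The process $\mathbf w=\sum\sigma_jW_j$ has continuous paths in $C^2(\T)$. The function $\tilde u=X_t-\mathbf w(t,X)$ solves
\[
\tilde u_t-(\tilde u_y/v)_y=v\,\mathbf w_{xx}(t,X)-p_y-(\varepsilon+\mathbf w_x(t,X))X_t .
\]
Solve alternately $X_t=\tilde u+\mathbf w(t,X)$ for $X$ and this linear parabolic equation for $\tilde u$. For short times the iteration preserves a ball of $CH^2\times(CH^1\cap L^2H^2)$ and contracts in $CH^1\times(CL^2\cap L^2H^1)$. This gives a unique maximal adapted solution.

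Equation \eqref{eqV} is linear in $V$, with coefficient $p\in CH^1$. Hence $V\in CH^1$, so $p\in CH^2$, and then $V\in CH^2$. The linear theory \cite{LR} applied to \eqref{eqU} gives $U\in CH^2\cap L^2H^3$. The differential inequalities of Section \ref{S3} hold up to the maximal time. By supermartingale convergence they bound, one after the other, all the norms in Proposition \ref{apriori} on bounded intervals. So the solution is global. Finally, \eqref{lin} is solved pathwise by the $L^2$ energy estimate.
\end{proof}

\subsection{Equations for perturbations}
We treat two cases together.

\emph{Case (N): two solutions.} Mark the second solution by bars and put $q=\bar P-P$. In all its Lagrangian fields replace $y$ by $y-y_*(t)$, with $y_*$ chosen so that $\xi=\bar X-X$ has zero mean. Then $\dot y_*=q$, so each barred field acquires the drift $-q\partial_y$. Put $\hat U=\bar U-U$ and $Z=\bar V-V$.

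\emph{Case (L): a solution of \eqref{lin}.} Define $\xi$, $q$, $\hat U$ and $Z$ by
\begin{equation}\label{dict}
\xi=-\Big(\frac{\partial^{-1}r}{\rho}\Big)\circ X,\qquad q+\hat U=w\circ X+\frac{U_y\xi}v,\qquad \int\hat U=0,\qquad Z=\hat U-\Big(\frac{\xi_y}v\Big)_y .
\end{equation}
Then $\int\xi=0$. A direct computation with It\^o's formula gives $\xi_t=\hat U-q(v-1)$ and
\begin{equation}\label{eqUhat}
\dd(q+\hat U)=\Big[\Big(\frac{\hat U_y}v-\frac{U_y\xi_y}{v^2}+\frac{\gamma p\,\xi_y}{v}\Big)_y-\varepsilon(q+\hat U)-qU_y\Big]\dd t+\sum_j\sigma_j'(X)\xi\,\dd W_j .
\end{equation}
In this case we set $\bar X=X$, $\bar v=v$, $\bar V=V$, and so on.

Let $X^s=(1-s)X+s\bar X$ and
\[
\fa=\int_0^1\frac{\dd s}{X^s_y},\qquad \fb=\gamma\int_0^1\frac{\dd s}{(X^s_y)^{\gamma+1}},\qquad m_j=\int_0^1\sigma_j'(X^s)\,\dd s,\qquad o_j=\langle m_j,\xi\rangle .
\]
In both cases $\hat U=Z+(\fa\xi_y)_y$, and
\begin{equation}\label{pert}
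\begin{aligned}
\xi_t&=Z+(\fa\xi_y)_y-q(\bar v-1),\\
\dd Z&=\big[a^2(\fb\xi_y)_y-\varepsilon\hat U-q\bar V_y\big]\dd t+\sum_j(m_j\xi-o_j)\,\dd W_j,\\
\dd q&=-\varepsilon q\,\dd t+\sum_jo_j\,\dd W_j .
\end{aligned}
\end{equation}
Our assumptions on the data give $(q,\xi,Z)\neq0$ at $t=0$. We write $\fs=|q|$ in case (N) and $\fs=0$ in case (L).

\section{A priori estimates}\label{S3}

\begin{definition}
A nonnegative process $\Gamma$ is \emph{tame} if for every $m\ge1$ there are $a_m,C_m>0$, independent of $a,S,\varepsilon$ and of the initial data, such that for $a<a_m$
\[
\limsup_{T\to\infty}\frac1T\int_0^T\E\Gamma^m\,\dd t\le C_m,
\]
and almost surely
\[
\limsup_{T\to\infty}\frac1T\int_0^T\Gamma^m\,\dd t\le C_m,\qquad \Gamma(t)^m=O(t).
\]
\end{definition}

Sums, products and positive powers of tame processes are tame. The letter $B$ denotes a tame process with $B\ge1$, which may change from line to line. The goal of this section is the following result.

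\begin{proposition}\label{apriori}
Under \eqref{standing},
\[
\|v\|_{L^\infty}+\|1/v\|_{L^\infty}\le B,\qquad \|U\|_{H^2}\le SB,\qquad \|V\|_{H^2}+\|v-1\|_{H^3}\le\delta B .
\]
\end{proposition}

Let $I$ and $b_j$ be the primitives of $U$ and $\varsigma_j$ with $\int vI=\int vb_j=0$. Then $|I|\le\|U\|$ and $\sum b_j^2\le CS^2$. Integrating \eqref{eqU} in $y$, we get $\dd I=(\varphi_t-p-\varepsilon I+\ell)\,\dd t+\sum b_j\,\dd W_j$ with $\ell$ independent of $y$. The constraint $\int vI=0$ gives $\ell=\|U\|^2+\int vp$. Hence $\psi=\varphi-I$ satisfies
\begin{equation}\label{eqpsi}
\psi_y=-V,\qquad \dd\psi=(p+\varepsilon I-\ell)\,\dd t-\sum_jb_j\,\dd W_j .
\end{equation}
Define $\Pi(v)=\int_1^v(1-s^{-\gamma})\,\dd s$ and
\[
\Phi=-\int\varphi,\qquad \Theta=\int(v-1)(1-v^{-\gamma}),\qquad \cD=\|U\|^2+a^2\Theta .
\]
By convexity, $0\le\Phi\le\Theta$ and $0\le\int\Pi(v)\le\Theta$. Also $\int v^{1-\gamma}=1+(\gamma-1)\int\Pi(v)$. Therefore
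\begin{equation}\label{ell}
a^2\le\ell\le a^2+C\cD,\qquad \varepsilon|I|\le\tfrac14a^2+\cD .
\end{equation}

\begin{lemma}\label{lemG}
The functional $G=\frac12\|U\|^2+a^2\int\Pi(v)-\frac14\int\psi$ satisfies $G\ge\frac14\|U\|^2+\frac18\Phi$ and
\begin{equation}\label{eqG}
\dd G\le(-\tfrac18\cD+CS^2)\,\dd t+\dd M,\qquad \dd\langle M\rangle\le C\delta^2\cD\,\dd t .
\end{equation}
Moreover $\|U\|/\delta$, $e^{KG}$ and $e^{K\|U\|}$ are tame for every fixed $K>0$.
\end{lemma}

\begin{proof}
We have $-\int\psi=\Phi+\int I$. Pinsker's inequality $\|v-1\|_{L^1}\le\sqrt{2\Phi}$ gives
\[
\Big|\int I\Big|=\Big|\int(1-v)I\Big|\le\tfrac12\Phi+\|U\|^2 .
\]
This yields the lower bound for $G$, and also $a^2G\le C\cD$. By \eqref{eqU} and \eqref{eqpsi}, the drift of $G$ is
\[
-\int\frac{U_y^2}v-\varepsilon\|U\|^2+\frac12\sum_j\|\varsigma_j\|^2+\frac14\Big(-a^2\Theta+\|U\|^2-\varepsilon\int I\Big).
\]
Since $\int v=1$, we have $\int U_y^2/v\ge(\int|U_y|)^2\ge\|U\|^2$. This proves the drift bound. Since $\int b_j=\int(1-v)b_j$, the quadratic variation has density at most $CS^2G\le C\delta^2\cD$.

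Let $\mathcal E=\exp(\kappa G/\delta^2)$. For every small enough $\kappa$, \eqref{eqG} gives
\[
\dd\mathcal E\le\kappa a^2(C-cG/\delta^2)\,\mathcal E\,\dd t+\dd M\le a^2(C_\kappa-\mathcal E)\,\dd t+\dd M .
\]
Localization bounds the time average of $\E\mathcal E$. The same bound with $3\kappa$ in place of $\kappa$ shows that (M1) applies to the martingale. Integrating the inequality, we then bound the pathwise time average of $\mathcal E$ and find $\mathcal E(t)=O(t)$. Since $\delta\to0$, the last assertion follows.
\end{proof}

\begin{lemma}\label{crit}
Let $\kappa\in\{a^2,1\}$, and let $\Gamma\ge0$ be an It\^o process with
\[
\dd\Gamma\le(-c\kappa\Gamma+C\cD\Gamma+\kappa B)\,\dd t+\dd M,\qquad \dd\langle M\rangle\le(\kappa B\Gamma+CS^2\Gamma^2)\,\dd t .
\]
Then $\Gamma$ is tame.
\end{lemma}

\begin{proof}
Fix $m\ge2$ and apply It\^o's formula to $\mathcal V=\Gamma^me^{KG}$. We bound the cross variation by the two quadratic variations. By \eqref{eqG}, the drift is at most
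\[
\mathcal V\big[-cm\kappa+(Cm-\tfrac18K+CK^2\delta^2)\cD+C(K+m^2)S^2\big]+Cm^2\kappa B\,\Gamma^{m-1}e^{KG}.
\]
Choose $K=16Cm$ and then $a$ small. Using $S^2\le\delta^2\kappa$ and Young's inequality, we get $\dd\mathcal V\le\kappa(B-c\mathcal V)\,\dd t+\dd M$. This bounds the time average of $\E\mathcal V$ for every $m$. So (M1) applies to the last martingale, and the pathwise bounds follow as in Lemma \ref{lemG}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Each step is an application of Lemma \ref{crit}.

\emph{Step 1: negative exponentials of $\psi$.} Fix $n\ge1$ and let $\Gamma=\int e^{-n\psi}$. By \eqref{eqpsi} and \eqref{ell}, its drift is at most $n\int e^{-n\psi}(2a^2+C\cD-p)$. We have $p=a^2e^{-\gamma(\psi+I)}\ge3a^2$ wherever $e^{-\psi}\ge3e^{\|U\|}$. So the drift is at most $(-na^2+C\cD)\Gamma+a^2B$. The quadratic variation has density at most $CS^2\Gamma^2$. Hence $\Gamma$ is tame.

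\emph{Step 2: weighted norms of $V$.} For $k=0,1,2$ let $V_k=\partial^kV$ and $\Gamma_k=\delta^{-2}\int e^{\gamma\psi}V_k^2$. By \eqref{eqV}, $\dd V_k=(-\gamma pV_k+f_k)\,\dd t+\sum\partial^k\varsigma_j\,\dd W_j$, where
\[
f_0=(\gamma p-\varepsilon)U,\qquad f_1=(\gamma p-\varepsilon)U_y-\gamma^2p\varphi_y^2,\qquad f_2=\partial_yf_1-\gamma p_yV_y .
\]
By \eqref{eqpsi} and \eqref{ell}, the drift of $\Gamma_k$ is at most
\begin{equation}\label{Vk}
\delta^{-2}\int e^{\gamma\psi}\Big[\big(-\gamma p-\tfrac12a^2+C\cD\big)V_k^2+2V_kf_k+2\sum_j|\partial^k\varsigma_j|^2\Big].
\end{equation}
Its quadratic variation has density at most $C\delta^{-2}\Gamma_k\sum_j\int e^{\gamma\psi}|\partial^k\varsigma_j|^2+CS^2\Gamma_k^2$.

Take $k=0$. Since $\varphi$ vanishes somewhere and $\psi_y=-V$,
\[
\|e^{\gamma\psi}\|_{L^\infty}\le2e^{\gamma\|U\|}+C\delta^2\Gamma_0 .
\]
Moreover $2Vf_0\le(\gamma p+\frac14a^2)V^2+(\gamma p+4a^2)U^2$ and $pe^{\gamma\psi}=a^2e^{-\gamma I}$. So \eqref{Vk} is at most $(-ca^2+C\cD)\Gamma_0+a^2B$, and $\Gamma_0$ is tame. By Step 1, so is
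\[
\|e^{-\psi}\|_{L^\infty}\le\int e^{-\psi}+\delta\,\Gamma_0^{1/2}\Big(\int e^{-(2+\gamma)\psi}\Big)^{1/2}.
\]
We have proved that $\|v^{\pm1}\|_{L^\infty}\le B$ and $\|V\|+\|\varphi\|_{H^1}\le\delta B$.

\emph{Step 3: norms of $U$.} By \eqref{eqU}, the drift of $\|U\|^2$ is at most
\[
-\int U_y^2/v+\int v(p-a^2)^2+CS^2\le-\|U\|^2+S^2B,
\]
because $a^2\delta\le S$. Hence $\|U\|\le SB$. Let now $k\in\{1,2\}$ and suppose that $\|\varphi\|_{H^k}\le\delta B$. By interpolation,
\[
\|[\partial^k,1/v]U_y\|\le B\|U\|^{1/4}\|\partial^{k+1}U\|^{3/4},\qquad \|\partial^kp\|\le SB,\qquad \sum_j\|\partial^k\varsigma_j\|^2\le S^2B .
\]
So the drift of $\|\partial^kU\|^2$ is at most $-B^{-1}\|\partial^{k+1}U\|^2+S^2B$. Interpolating once more with $\|U\|\le SB$, we bound it by $-\|\partial^kU\|^2+S^2B$. Hence $\|\partial^kU\|\le SB$.

\emph{Step 4: conclusion.} Step 3 applies with $k=1$. Since
\[
\|\varphi_y^2\|\le C\|\varphi_y\|^{3/2}\|U_y-V_y\|^{1/2},
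\]
we have $\|f_1\|\le a^2\delta B(1+\Gamma_1^{1/4})$. Then \eqref{Vk} and Young's inequality show that $\Gamma_1$ is tame, so $\|\varphi\|_{H^2}\le\delta B$. Now Step 3 applies with $k=2$. It follows that $\|f_2\|\le a^2\delta B$, and $\Gamma_2$ is tame. Since $\varphi_y=U-V$, the proof is complete.
\end{proof}

To leading order, the density pattern is Gaussian.

\begin{lemma}\label{gauss}
Under \eqref{range}, almost surely
\[
\limsup_{T\to\infty}\Big|\frac1T\int_0^T\|V/\delta\|_{-3}^{2/3}\,\dd t-\mathfrak m\Big|\le C\delta^{2/3}.
\]
\end{lemma}

\begin{proof}
Let $x_*(t)=\int(X-y)\,\dd y$, and let $g$ solve
\[
\dd g=-\gamma a^2g\,\dd t+\delta^{-1}\sum_{j\ne0}\sigma_j(y+x_*)\,\dd W_j,\qquad g(0)=0 .
\]
The shift by $x_*$ rotates each pair $(\dd W_j,\dd W_{-j})$. By L\'evy's characterization, $g$ is therefore an Ornstein--Uhlenbeck process. In equilibrium, its two real Fourier coefficients of order $j$ have variance $(2\pi j)^{-6}/(2\gamma)$. By the ergodic theorem, the time average of $\|g\|_{-3}^{2/3}$ tends to $\mathfrak m$.

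By Proposition \ref{apriori}, $\|X-y-x_*\|_{L^\infty}\le\delta B$ and $\|p-a^2\|_{L^\infty}\le a^2\delta B$. Also $a\le\delta$. Hence $\Delta=V/\delta-g$ has drift $-\gamma a^2\Delta+O_{L^2}(a^2\delta B)$, and the squared $L^2$ norms of its noise coefficients sum to at most $a^2\delta^2B$. By Lemma \ref{crit}, $\|\Delta\|^2/\delta^2$ is tame, and the claim follows.
\end{proof}

\section{A functional for perturbations}\label{S4}

In this section \eqref{range} holds. Then $\omega\ge a^2$ and, for some $c=c(\theta)$,
\begin{equation}\label{small}
\delta+\sqrt\omega+\frac{a^2}{\omega}+\frac{S^2}{\omega^2}\le a^c .
\end{equation}

\subsection{Slow and fast variables}
We split $\xi$ into the slow part $\zeta=-\partial^{-2}Z$ and the fast part $\eta=\xi-\zeta$. By \eqref{pert},
\begin{align}
\xi_t&=(\fa\eta_y)_y+((\fa-1)\zeta_y)_y-q(\bar v-1),\label{eqxi}\\
\dd\zeta&=(q\,\partial^{-1}\bar V+\fr)\,\dd t+\sum_jn_j\,\dd W_j,\label{eqzeta}
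\end{align}
where $n_j=-\partial^{-2}(m_j\xi)$ and $\fr=\partial^{-1}((\varepsilon\fa-a^2\fb)\xi_y)-\varepsilon\zeta$. Introduce the weight $\varpi=(v^3/\fa)^{1/2}$. Proposition \ref{apriori}, applied to both solutions in case (N), and \eqref{mult} give
\begin{equation}\label{coef}
\begin{gathered}
\|\fa-1\|_{H^3}+\|\varpi-1\|_{H^3}\le\delta B,\qquad \|1/\varpi\|_{L^\infty}\le B,\qquad \|\varpi_t\|_{L^\infty}\le(S+\fs)B,\\
\|\fr\|_{-2}\le a^2B(\|\eta\|_{-2}+\|\zeta\|_{-2}).
\end{gathered}
\end{equation}
Fix a constant $\iota\in(0,1)$, to be chosen later, and define
\begin{gather*}
e=\delta^{-1}\partial^{-3}\bar V,\qquad \Omega=(\|e\|^2+\iota^2)^{1/3},\qquad \hat e=\Omega^{-3/2}e,\\
\tilde Y=S\omega^{-1/2}\partial^{-2}\zeta,\qquad Y=\Omega^{-1/2}\tilde Y,\qquad f=S(\varpi\,\partial^{-3}\xi-\partial^{-3}\zeta),\\
H=\|f\|^2,\qquad R=q^2+\|Y\|^2+4H,\qquad D=S^2\|v^{3/2}\partial^{-2}\eta\|^2,\qquad N=S\|\eta\|_{-3}.
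\end{gather*}
Thus $R$ is the squared size of the perturbation, and it vanishes only if $(q,\xi,Z)=0$. The quantity $D$ is the dissipation of the fast part. Since
\begin{equation}\label{fsplit}
f=S\varpi\,\partial^{-3}\eta+S(\varpi-1)\partial^{-3}\zeta,
\end{equation}
we have
\begin{equation}\label{sizes}
\begin{gathered}
S\|\zeta\|_{-2}=\sqrt{\omega\Omega}\,\|Y\|\le B\sqrt{\omega R},\qquad S\|\eta\|_{-2}\le B\sqrt D,\\
N\le B\min(\sqrt D,\sqrt R),\qquad \|f\|+S\|\xi\|_{-3}\le B(N+\sqrt{\omega R}).
\end{gathered}
\end{equation}

We call a quantity \emph{negligible} if its modulus is at most $a^c(D+\omega BR)$ for some $c>0$ and some tame $B$. The letter $\mathcal N$ denotes such quantities. The coefficient of $D$ in this definition is deterministic. Nevertheless, for every $c>0$,
\begin{equation}\label{rule}
a^cB\,(N+\sqrt{\omega R})(\sqrt D+\sqrt{\omega R})\quad\text{is negligible.}
\end{equation}
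By \eqref{sizes} and Young's inequality, only $a^cBN\sqrt D$ needs an argument. It is at most $a^cB_1\min(D,\sqrt{RD})$ with $B_1$ tame. Where $a^{c/2}B_1\le1$, this is at most $a^{c/2}D$. Elsewhere we multiply it by $(a^{c/2}B_1)^n\ge1$, with $n$ so large that $a^{cn/2}\le a\le\sqrt\omega$. This gives $a^cB\sqrt{\omega RD}\le a^c(D+\omega B^2R)$.

\begin{lemma}\label{lemnoise}
We have
\begin{gather}
\Big|\sum_jo_j^2-D-\omega\Omega\|Y\|^2\Big|\le2\sqrt{\omega\Omega D}\,\|Y\|+\mathcal N,\label{obs}\\
\sum_j\|n_j\|_{-2}^2\le CD+BR .\label{nj}
\end{gather}
\end{lemma}

\begin{proof}
For $\phi\in H^3$ let $O(\phi)=(\sum_j\langle m_j\xi,\phi\rangle^2)^{1/2}$, and put $\chi=\partial^{-2}\xi$. We claim that
\begin{align}
O(\phi)&\le S\|\phi\|_{L^\infty}\|v^{3/2}\chi\|+SB\|\phi\|_{H^3}\|\xi\|_{-3},\label{O1}\\
\big|O(1)-S\|v^{3/2}\chi\|\big|&\le S\delta B\|\xi\|_{-3}.\label{O2}
\end{align}
In case (L), $m_j=\sigma_j'(X)$. In case (N), replacing $m_j$ by $\sigma_j'(X)$ changes $O(\phi)$ by at most $CS\|\phi\|_{L^\infty}\|\xi\|^2$, and
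\[
\|\xi\|^2\le\|\xi\|_3\|\xi\|_{-3}\le\delta B\|\xi\|_{-3}.
\]
So we may assume that $m_j=\sigma_j'(X)$. The functions $\sigma_j'''/S$, $j\ne0$, form an orthonormal basis of the zero-mean subspace of $L^2$. Hence $O(\phi)=S\sup\langle k(X)\phi,\xi\rangle$, the supremum being over zero-mean $k$ with $\|k''\|\le1$. Two integrations by parts give
\[
\langle k(X)\phi,\xi\rangle=\int\big((\chi v\phi)\circ X^{-1}\big)\,k''\,\dd x+\big\langle\chi,\ k'(X)(v_y\phi+2v\phi_y)+k(X)\phi_{yy}\big\rangle .
\]
The last term is at most $\|\chi\|_{-1}=\|\xi\|_{-3}$ times the $H^1$ norm of the second factor. That norm is at most $B\|\phi\|_{H^3}$, and at most $\delta B$ if $\phi=1$. The supremum of the first term is the $L^2$ norm of the zero-mean part of $(\chi v\phi)\circ X^{-1}$. This function has norm $\|v^{3/2}\chi\phi\|$. For $\phi=1$ its mean is $\langle\chi,v^2-1\rangle$, which is at most $\delta B\|\xi\|_{-3}$ in modulus. This proves \eqref{O1} and \eqref{O2}.

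Now write $Sv^{3/2}\chi=Sv^{3/2}\partial^{-2}\eta+Sv^{3/2}\partial^{-2}\zeta$. The first summand has norm $\sqrt D$. The norm of the second differs from $\sqrt{\omega\Omega}\|Y\|$ by at most $\delta B\sqrt{\omega R}$. Squaring \eqref{O2} and using \eqref{sizes} and \eqref{rule}, we obtain \eqref{obs}.

Finally, $\sum_j\|n_j\|_{-2}^2=\sum_\phi(2\pi l)^{-8}O(\phi)^2$, where $\phi$ runs over $\sqrt2\cos(2\pi ly)$ and $\sqrt2\sin(2\pi ly)$, $l\ge1$. Since $\sum l^{-8}l^6<\infty$, \eqref{nj} follows from \eqref{O1} and \eqref{sizes}.
\end{proof}

The weight $\varpi$ was chosen so that $D$ is also the rate at which $f$ is dissipated.

\begin{lemma}\label{lemfast}
The drift $A_f$ of $f$ satisfies $|\langle f,A_f\rangle+D|\le\mathcal N+\fs BR$.
\end{lemma}

\begin{proof}
By \eqref{eqzeta},
\[
A_f=S\big[\varpi\,\partial^{-3}\xi_t+\varpi_t\,\partial^{-3}\xi-\partial^{-3}(q\,\partial^{-1}\bar V+\fr)\big].
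\]
We insert \eqref{eqxi} and \eqref{fsplit}. With $\phi=\varpi^2\partial^{-3}\eta$, the main term is
\[
S^2\langle\phi,\partial^{-2}(\fa\eta_y)\rangle=-S^2\big\langle\partial^3(\fa\,\partial^{-2}\phi),\partial^{-2}\eta\big\rangle .
\]
By the Leibniz rule and \eqref{coef}, $\partial^3(\fa\,\partial^{-2}\phi)$ differs from $\fa\varpi^2\partial^{-2}\eta=v^3\partial^{-2}\eta$ by at most $\delta B\|\eta\|_{-3}$ in $L^2$. So the main term equals $-D$ up to an error $\delta BN\sqrt D$, which is negligible by \eqref{rule}.

By \eqref{mult}, \eqref{coef} and \eqref{sizes}, the other terms satisfy
\begin{align*}
S^2\big|\langle\varpi(\varpi-1)\partial^{-3}\zeta,\partial^{-2}(\fa\eta_y)\rangle\big|&\le\delta B\sqrt{\omega RD},\\
S\big|\langle\varpi f,\partial^{-2}((\fa-1)\zeta_y)\rangle\big|\le S\|\varpi f\|_1\|(\fa-1)\zeta_y\|_{-3}&\le\delta B\sqrt{\omega R}\,(\sqrt D+\sqrt{\omega R}),\\
S\big|\langle f,\varpi_t\,\partial^{-3}\xi\rangle\big|&\le SB(N+\sqrt{\omega R})^2+\fs BR,\\
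S|q|\,\|f\|\big(\|\varpi\,\partial^{-3}(\bar v-1)\|+\|\bar V\|_{-4}\big)&\le S\delta BR=\omega^{3/2}BR,\\
S\|f\|\,\|\fr\|_{-3}&\le a^2B\sqrt R\,(\sqrt D+\sqrt{\omega R}).
\end{align*}
Apart from $\fs BR$, all of these are negligible by \eqref{small} and \eqref{rule}.
\end{proof}

\subsection{The differential inequality}
The following lemma is proved in Appendix \ref{App}.

\begin{lemma}\label{model}
For $s=(q,z,h)\in\mathbb R^3\setminus\{0\}$ let $\cL_0=\frac12(z^2+h^2)\partial_q^2+q\partial_z$. For every $\tau>0$ there are $n\in\mathbb N$ and a polynomial $\mathcal P(q,z,h^2)$, homogeneous of degree $2n$ in $s$, such that
\[
\big|\cL_0\big(\log|s|+\mathcal P/|s|^{2n}\big)-\lambda_0\big|\le\tau .
\]
\end{lemma}

Given $\tau\in(0,1)$, we take this $\mathcal P$, put $z=\langle Y,\hat e\rangle$, and define
\[
F_0=\frac12\log R+\frac{\mathcal P(q,z,\|Y\|^2-z^2)}{R^n},\qquad F_\pm=F_0\pm L\frac HR .
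\]
Since $\|\hat e\|\le1$, the differences $F_\pm-\frac12\log R$ are bounded.

\begin{proposition}\label{key}
For every $\tau\in(0,1)$ one can choose $L$ and $\iota$ so that the following holds for small $a$. As long as $R>0$, we have $\dd F_\pm=\mathcal G_\pm\,\dd t+\dd M_\pm$, where $\dd\langle M_\pm\rangle\le(CD/R+B)\,\dd t$ and
\begin{equation}\label{keyineq}
\mp\big(\mathcal G_\pm-\lambda_0\omega\|e\|^{2/3}\big)\ge\frac DR-2\tau\omega\big(1+\|e\|^{2/3}\big)-(a^c\omega+\fs)B .
\end{equation}
Here $C$ and $B$ depend on $\tau$.
\end{proposition}

\begin{proof}
\emph{Step 1: It\^o's formula.} Let $F=F_\pm$. We regard it as a function of the It\^o process $(q,\tilde Y,e,f)$, which takes values in $\mathbb R\times(L^2)^3$. We use homogeneity and the bound $\Omega\ge\iota^{2/3}$. They show that the derivatives of $F$ of orders one and two are bounded by $CR^{-k/2}$, where $k$ counts the derivatives taken in $q$, $\tilde Y$ and $f$.

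By \eqref{eqV}, including the drift $-q\partial_y$ in case (N), the drift of $e$ has norm at most $(a^2+\fs)B$. The squared norms of its noise coefficients sum to at most $Ca^2$. By \eqref{eqzeta} and $S\delta=\omega^{3/2}$, the drift of $\tilde Y$ is $\omega qe+S\omega^{-1/2}\partial^{-2}\fr$. By \eqref{coef} and \eqref{sizes},
\[
\sqrt R\;S\omega^{-1/2}\|\fr\|_{-2}\le\frac{a^2}{\omega}B\big(\sqrt{\omega RD}+\omega R\big)=\mathcal N .
\]
The term $\varepsilon q^2$ is negligible too.

Let $J$ be the sum of the squared norms of the noise coefficients of $\tilde Y$ and $f$, plus $R$ times the same sum for $e$. By \eqref{nj} and \eqref{small},
\[
J\le C\frac{S^2}{\omega}(D+BR)+Ca^2R=\mathcal N .
\]
By \eqref{obs}, $\sum o_j^2\le CD+\omega BR$. Hence $(J\sum o_j^2)^{1/2}$ is negligible. Consequently every second order term in It\^o's formula, except $\frac12\sum o_j^2\,\partial_q^2F$, is of the form $\mathcal N/R$. The bound on $\langle M_\pm\rangle$ follows as well.

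Now regard $F$ as a function of $(q,Y,\hat e,H)$, and put
\[
\cL=\tfrac12\|Y\|^2\partial_q^2+q\,\hat e\cdot\nabla_Y,\qquad \cA=\tfrac12\partial_q^2-2\partial_H .
\]
The drift $\omega qe$ of $\tilde Y$ corresponds to the drift $\omega\Omega q\hat e$ of $Y$. By \eqref{obs} and Lemma \ref{lemfast},
\begin{equation}\label{drift}
\big|\mathcal G_\pm-\omega\Omega\,\cL F-D\,\cA F\big|\le\sqrt{\omega\Omega D}\,\|Y\|\,|\partial_q^2F|+\frac{\mathcal N}R+\fs B .
\end{equation}

\emph{Step 2: the slow and fast operators.} The operator $\hat e\cdot\nabla_Y$ sends $z$ to $\|\hat e\|^2$, and it sends $\|Y\|^2-z^2$ to $2z(1-\|\hat e\|^2)$. So Lemma \ref{model} gives
\[
|\cL F_0-\lambda_0|\le\tau+C_1\Big(1-\|\hat e\|^2+\frac HR\Big),\qquad |\partial_q^2F_0|+|\cA F_0|\le\frac{C_1}R,
\]
where $C_1$ depends only on $\tau$. Next, $|\cL(H/R)|+R|\partial_q^2(H/R)|\le C_2H/R$ with $C_2$ absolute. The corrector $H/R$ is useful because of the following inequality. With $Q=q^2+\|Y\|^2$ and $4H\le R$,
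\begin{equation}\label{barrier}
-\cA\frac HR=\frac{2Q+H}{R^2}-\frac{4Hq^2}{R^3}\ge\frac{Q+H}{R^2}\ge\frac1{4R}.
\end{equation}

\emph{Step 3: conclusion.} By Young's inequality,
\[
\sqrt{\omega\Omega D}\,\|Y\|\,|\partial_q^2F|\le\tau\omega\Omega+\Big(\frac{C_1^2}\tau+1\Big)\frac DR+C_2^2L^2\,\frac{\omega\Omega H}R .
\]
The quantity $\omega\Omega H$ is negligible by \eqref{sizes} and \eqref{rule}. Also $\Omega(1-\|\hat e\|^2)=\iota^2/\Omega^2\le\iota^{2/3}$. Choose $L=4(C_1+C_1^2/\tau+3)$. Then \eqref{drift} and \eqref{barrier} yield
\[
\mp(\mathcal G_\pm-\lambda_0\omega\Omega)\ge\frac{2D}R-2\tau\omega\Omega-C_1\omega\iota^{2/3}-\frac{\mathcal N}R-\fs B .
\]
Finally, $0\le\Omega-\|e\|^{2/3}\le\iota^{2/3}$ and $\lambda_0<1$. Choosing $\iota$ with $(C_1+3)\iota^{2/3}\le\tau$, we obtain \eqref{keyineq}.
\end{proof}

\section{Lyapunov exponents}\label{S5}

\subsection{Growth of the weak norm}
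Assume \eqref{range}. We integrate \eqref{keyineq} and apply (M2) to $\pm M_\pm$, with $\kappa\le\min(1/C,a^c\omega)$. The term $\kappa\langle M_\pm\rangle$ is then absorbed by the terms $D/R$ and $a^c\omega B$.

In particular $F_-$ is bounded below on bounded time intervals, so $R$ never vanishes. Lemma \ref{gauss} applies to $\|e\|=\|\bar V/\delta\|_{-3}$, because this norm is invariant under translations. We conclude that, almost surely, for all large $T$,
\begin{equation}\label{growth}
\Big|\frac{\log R(T)}{2T}-\Lambda\omega\Big|\le3\tau(1+\mathfrak m)\,\omega+\frac1T\int_0^T\fs B\,\dd t ,
\end{equation}
provided that $a$ is small enough in terms of $\tau$.

\subsection{The energy norm}
In this subsection we are in case (L) and assume only \eqref{standing}. Put $\Psi=\partial^{-1}Z$ and $E=\|\hat U\|^2+\|\Psi\|^2$. The function $\hat\varphi=\xi_y/v$ has zero-mean part $\partial^{-1}\hat U-\Psi$, and $\int v\hat\varphi=0$. Hence $\|\hat\varphi\|+\|\xi\|_{H^1}\le B\sqrt E$. By \eqref{dict}, $r\circ X=-(\xi/v)_y/v$, and therefore
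\begin{equation}\label{equiv}
B^{-1}\|(r,w)\|_{L^2\times L^2}^2\le q^2+E\le B\|(r,w)\|_{L^2\times L^2}^2 .
\end{equation}

\begin{lemma}\label{energy}
We have $\sum_jo_j^2\le S^2BE$ and
\[
\dd E\le\big[-a^2E+(\delta+a^2)a^2BE+\delta B|q|\sqrt E\big]\dd t+\dd M,\qquad \dd\langle M\rangle\le BE^2\,\dd t .
\]
\end{lemma}

\begin{proof}
The bounds on the noise follow from $\sum_j\|\sigma_j'(X)\xi\|^2\le S^2BE$. We use \eqref{eqUhat}, together with $\|U_y\|_{L^\infty}\le SB$ and $\int\hat U_y^2/v\ge\|\hat U\|^2$. They show that the drift of $\|\hat U\|^2$ is at most
\[
-\|\hat U\|^2+(S^2+a^4)BE+SB|q|\sqrt E .
\]
By \eqref{pert}, the drift of $\Psi$ is the zero-mean part of $\gamma a^2v^{-\gamma}\hat\varphi-\varepsilon\partial^{-1}\hat U-qV$. Since $\|v^{-\gamma}-1\|_{L^\infty}\le\delta B$, the drift of $\|\Psi\|^2$ is at most
\[
-2\gamma a^2\|\Psi\|^2+Ca^2\|\Psi\|\,\|\hat U\|+(a^2\delta+S^2)BE+\delta B|q|\sqrt E .
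\]
We add the two bounds and use Young's inequality and $S=\delta a$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
In case (L) we have $\fs=0$. So, given $\tau'>0$, \eqref{growth} shows that for small $a$ the upper and lower limits of $t^{-1}\log\sqrt R$ lie within $\tau'\omega$ of $\Lambda\omega$. We have $R\le B(q^2+E)$, and tame processes grow at most linearly. By \eqref{equiv}, $\underline\lambda\ge(\Lambda-\tau')\omega$.

For the upper bound let $\lambda_1=(\Lambda+2\tau')\omega$. Since $|q|\le\sqrt R$, the function $B|q|e^{-\lambda_1t}$ is almost surely integrable on $(0,\infty)$. By Lemma \ref{energy},
\[
\dd\log(E+e^{2\lambda_1t})\le\big(2\lambda_1+a^2B+B|q|e^{-\lambda_1t}\big)\dd t+\dd M,\qquad \dd\langle M\rangle\le B\,\dd t .
\]
By (M1) and \eqref{equiv}, $\overline\lambda\le\lambda_1+Ca^2$. Since $a^2/\omega\to0$, it suffices to take $\tau'=\tau/3$.
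\end{proof}

\begin{proof}[Proof of Theorem \ref{nosync}]
We are in case (N). Fix $\tau\in(0,1)$ with $3\tau(1+\mathfrak m)\le\Lambda/2$. Proposition \ref{apriori} gives $R\le q^2+B$. The martingale in \eqref{eqP} has quadratic variation $O(t)$, so $|q(t)|=O(t)$ almost surely. Hence $\limsup T^{-1}\log R(T)\le0$, and \eqref{growth} forces
\[
\liminf_{T\to\infty}\frac1T\int_0^T|q|B\,\dd t\ge\frac{\Lambda\omega}2 .
\]
The time average of $B^2$ is asymptotically at most $C$. Since $q=\int(\bar\rho\bar u-\rho u)\,\dd x$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
Now $\delta\le a^{1+\theta}$. Put $\hat E=E+q^2/a^2$. Then $\delta|q|\sqrt E\le a^{2+\theta}\hat E$ and $a^{-2}\sum o_j^2\le\delta^2BE$. By Lemma \ref{energy} and the equation for $q$ with $\varepsilon=a^2$,
\[
\dd\log\hat E\le(-a^2+a^{2+\theta}B)\,\dd t+\dd M,\qquad \dd\langle M\rangle\le B\,\dd t .
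\]
This holds as long as $\hat E>0$; if $\hat E$ vanishes, it stays zero. By (M1) and \eqref{equiv}, $2\overline\lambda\le-a^2+Ca^{2+\theta}$.
\end{proof}

\appendix
\section{The random oscillator}\label{App}

We use the following classical fact \cite{Hal,DG}; see also \cite{CTT,Kha}. If $\beta$ is a Brownian motion, then every solution of
\begin{equation}\label{osc}
\dd z=q\,\dd t,\qquad \dd q=z\,\dd\beta
\end{equation}
with deterministic nonzero data satisfies $t^{-1}\log|(q,z)|\to\lambda_0$ almost surely. We recall where the value comes from. The ratio $\nu=q/z$ solves $\dd\nu=-\nu^2\dd t+\dd\beta$ on the projective line. Its unique stationary density is proportional to
\[
\int_0^\infty e^{-2l(\nu-l/2)^2-l^3/6}\,\dd l .
\]
The exponent is the principal value of the mean of $\nu$, namely
\[
\frac{\int_0^\infty l^{1/2}e^{-l^3/6}\,\dd l}{2\int_0^\infty l^{-1/2}e^{-l^3/6}\,\dd l}=\lambda_0\approx0.289 .
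\]

\begin{proof}[Proof of Lemma \ref{model}]
The operator $\cL_0$ generates the linear system
\[
\dd q=z\,\dd\beta+h\,\dd\beta',\qquad \dd z=q\,\dd t,\qquad \dd h=0,
\]
with $\beta'$ independent of $\beta$. We first show that every invariant measure of the direction $s_t/|s_t|$ is carried by $\{h=0\}$.

Otherwise, the restriction of that measure to the invariant set $\{h\ne0\}$ would give a solution for which the law of $|s_t|/|h|$ is constant in time. Let $\Xi_{l,t}$ be the flow of \eqref{osc} from time $l$ to time $t$. Conditionally on $\beta$ and $s_0$, the vector $(q_t,z_t)/h$ is Gaussian, and its covariance has trace
\[
\int_0^t|\Xi_{l,t}(1,0)|^2\,\dd l .
\]
Since $\lambda_0>0$, Fatou's lemma shows that this trace tends to infinity almost surely. Hence $|s_t|/|h|\to\infty$ in probability, a contradiction.

It follows that the smooth, $0$-homogeneous function $\cL_0\log|s|$ has mean $\lambda_0$ under every invariant measure of the direction. The sphere is compact, so the Krylov--Bogoliubov argument gives
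\[
\frac1T\big(\E\log|s_T|-\log|s_0|\big)\longrightarrow\lambda_0\qquad\text{uniformly in }s_0\ne0 .
\]
The left-hand side equals $\cL_0F_T(s_0)$, where $F_T(s_0)=T^{-1}\int_0^T\E\log|s_t|\,\dd t$. The linear flow and its inverse have all moments, so $F_T$ is smooth. The function $F_T-\log|s|$ is $0$-homogeneous, even in $s$ and even in $h$. Fix $T$ large, and approximate this function in $C^2$ on the sphere by a polynomial with the same symmetries. Multiplying its monomials by powers of $|s|^2$ makes it homogeneous, which gives $\mathcal P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBPlag} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, \emph{Lagrangian chaos and scalar advection in stochastic fluid mechanics}, J. Eur. Math. Soc. 24 (2022).

\bibitem{BBP} J. Bedrossian, A. Blumenthal, S. Punshon-Smith,\emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, Invent. Math. 227 (2022).

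\bibitem{BP} J. Bedrossian, S. Punshon-Smith, \emph{Chaos in stochastic 2d Galerkin--Navier--Stokes}, Comm. Math. Phys. 405 (2024).

\bibitem{BFH} D. Breit, E. Feireisl, M. Hofmanov\'a, \emph{On the long-time behavior of compressible fluid flows excited by random forcing}, Ann. Inst. H. Poincar\'e C 41 (2024), 961--993.

\bibitem{BFHM} D. Breit, E. Feireisl, M. Hofmanov\'a, B. Maslowski, \emph{Stationary solutions to the compressible Navier--Stokes system driven by stochastic forces}, Probab. Theory Related Fields 174 (2019).

\bibitem{CTT} A. Comtet, C. Texier, Y. Tourigny, \emph{Lyapunov exponents, one-dimensional Anderson localization and products of random matrices}, J. Phys. A 46 (2013), 254003.

\bibitem{CGT} M. Coti Zelati, N. Glatt-Holtz, K. Trivisa, \emph{Invariant measures for the stochastic one-dimensional compressible Navier--Stokes equations}, Appl. Math. Optim. 83 (2021), 1487--1522.

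\bibitem{CH} M. Coti Zelati, M. Hairer, \emph{A noise-induced transition in the Lorenz system}, Comm. Math. Phys. 383 (2021), 2243--2274.

\bibitem{DG} B. Derrida, E. Gardner, \emph{Lyapounov exponent of the one dimensional Anderson model: weak disorder expansions}, J. Physique 45 (1984), 1283--1295.

\bibitem{DPS} D. Donatelli, L. Pescatore, S. Spirito, \emph{Invariant measures for the one-dimensional stochastic Navier--Stokes--Korteweg equations}, arXiv:2606.07423.

\bibitem{EKMS} W. E, K. Khanin, A. Mazel, Ya. Sinai, \emph{Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. 151 (2000), 877--960.

\bibitem{HPRY} M. Hairer, S. Punshon-Smith, T. Rosati, J. Yi, \emph{Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations}, arXiv:2411.10419.

\bibitem{HR} M. Hairer, T. Rosati, \emph{Spectral gap for projective processes of linear SPDEs}, arXiv:2307.07472.

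\bibitem{HS} M. Hairer, D. Stacy, \emph{Asymptotics of Lyapunov exponents and phase transitions for fluids with degenerate forcing}, arXiv:2607.05097.

\bibitem{Hal} B. I. Halperin, \emph{Green's functions for a particle in a one-dimensional random potential}, Phys. Rev. 139 (1965), A104--A117.

\bibitem{Kanel} Ya. I. Kanel', \emph{On a model system of equations of one-dimensional gas motion}, Differ. Uravn. 4 (1968), 721--734.

\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, \emph{Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas}, J. Appl. Math. Mech. 41 (1977), 273--282.

\bibitem{Kha} R. Khasminskii, \emph{Stochastic Stability of Differential Equations}, 2nd ed., Springer, 2012.

\bibitem{LLL} Z. Lian, R. Liu, K. Lu, \emph{Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise}, arXiv:2608.18075.

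\bibitem{LR} W. Liu, M. R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.

\bibitem{PR} S. Punshon-Smith, T. Rosati, \emph{Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations}, arXiv:2609.01697.

\bibitem{Sinai} Ya. G. Sinai, \emph{Two results concerning asymptotic behavior of solutions of the Burgers equation with force}, J. Stat. Phys. 64 (1991), 1--12.

\bibitem{WM} M. Wilkinson, B. Mehlig, \emph{Path coalescence transition and its applications}, Phys. Rev. E 68 (2003), 040101.

\bibitem{chaotic} \emph{The Navier--Stokes equations are chaotic}, preprint, arXiv:2612.09214.

\end{thebibliography}

\end{document}
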